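\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dens}{\overline{\operatorname{dens}}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}

\title[Degree growth of subvarieties]{Degree growth of subvarieties under general endomorphisms of $\PP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N,d\geq 2$, and in every characteristic, we show that a Zariski general endomorphism $f$ of $\PP^N$ of degree $d$ satisfies $\deg(f^n(V))^{1/n}\to d^{\dim V}$ for every proper subvariety $V$. Hence most endomorphisms over a large finite field of given characteristic have no preperiodic subvariety of intermediate dimension, and postcritically finite maps are not Zariski dense in any characteristic.
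\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field, let $N\geq 2$, and consider a morphism $f:\PP^N\to\PP^N$ of degree $d\geq 2$ over $k$. For a subvariety $V\subseteq\PP^N$ (always irreducible), the projection formula gives
\begin{equation}\label{eq:proj}
\deg(f^n(V))\cdot\deg(f^n|_V)=d^{n\dim V}\deg(V).
\end{equation}
It does not say how the growth is shared between the two factors on the left. When $V$ is preperiodic, as a subtorus is for the power map, all of it goes to the second factor. We show that for a general map the first factor takes essentially all of it, for every proper subvariety at once.

\subsection{The degree of an iterated image}
Write $\Hom_d^N$ for the variety of endomorphisms of $\PP^N$ of degree $d$.

\begin{theorem}\label{th:main}
Fix $N\geq 2$, $d\geq 2$, and a characteristic $p\geq 0$. There is a non-empty Zariski open $U\subseteq\Hom_d^N$, defined over the prime field, with the following property. If $k$ has characteristic $p$, if $f\in U(k)$, and if $V\subsetneq\PP^N$ is any subvariety, then $f:f^j(V)\to f^{j+1}(V)$ is birational for all $j$ outside a set of density zero. In particular,
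\[\lim_{n\to\infty}\deg(f^n(V))^{1/n}=d^{\dim V}.\]
\end{theorem}

The set $U$ is open and does not depend on $\deg(V)$. The statement therefore has content over $\overline{\mathbb{Q}}$ and $\overline{\FF}_p$, where one cannot afford to discard countably many hypersurfaces from $\Hom_d^N$.

Degrees of iterated images were recently studied by Saleh and Yap~\cite{sy}, for ample curves in $\PP^1\times\PP^1$ under a pair of polynomials $(g_1,g_2)$, not both exceptional. They show that the growth is maximal unless the curve is preperiodic for some $(g_1^a,g_2^b)$. On $\PP^N$, the earlier results known to us concern the weaker assertion that $V$ is not preperiodic, and are in characteristic $0$. Fakhruddin~\cite[Theorem~1.2]{fak14} proved that the \emph{generic} endomorphism has no periodic subvariety of intermediate dimension. For general maps over $\CC$, Gauthier and Taflin~\cite{gt} treat special (in particular, preperiodic) subvarieties of positive dimension and bounded degree. Outside a closed set of maps depending on the bound, they show that there are none when $N=2$, and that they lie in a hypersurface when $N>2$.

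Theorem~\ref{th:main} says that $\deg(f^n|_V)=e^{o(n)}$. We expect more, but do not prove it.

\begin{conjecture}
For $f$ in a non-empty Zariski open subset of $\Hom_d^N$ and any $V\subsetneq \PP^N$, the sequence $\deg(f^n|_V)$ is bounded.
\end{conjecture}

\subsection{Finite fields and postcritical finiteness}
A separable endomorphism is \emph{postcritically finite} (PCF) if each component of its critical locus is preperiodic. Over $\overline{\FF}_p$ all points are preperiodic, and so in dimension one every separable map is PCF. In higher dimension the situation is reversed.

\begin{theorem}\label{th:finite}
Fix $N\geq2$, $d\geq 2$, and a prime $p$.
\begin{enumerate}
\item As $q$ runs through the powers of $p$, a proportion $1-O(1/q)$ of the maps in $\Hom_d^N(\FF_q)$ have no preperiodic subvariety $V$ with $0<\dim V<N$, over any extension field.
\item For these maps, every point that is not algebraic over $\FF_p$ has a Zariski dense orbit.
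\item In characteristic $p$, the PCF maps lie in a proper Zariski closed subset of $\Hom_d^N$.
\end{enumerate}
\end{theorem}

Ingram, Ramadas, and Silverman~\cite{irs}, working in characteristic $0$ with $d\geq 3$, asked whether the PCF maps lie in a proper closed subset, and proved this for maps of tail length at most $2$. Gauthier, Taflin, and Vigny~\cite{gtv} answered the question over $\CC$, by means of bifurcation theory and arithmetic equidistribution. Neither tool is available over $\overline{\FF}_p$, where heights vanish identically. Olechnowicz and Weinreich~\cite{ow} have extended a result of~\cite{irs} on the general critical locus to all characteristics. Theorem~\ref{th:finite} answers the question itself in every positive characteristic, and the same argument gives an algebraic proof in characteristic~$0$.

The heights that we use are geometric ones, attached to tangent planes. On the one hand, the tangent plane of $f^j(V)$ has small height over the function field, because it is controlled by the canonical class. On the other, if $f^n$ identifies several points of $f^j(V)$, then their tangent planes are pull-backs of a single plane along different branches of $f^{-n}$. In Section~\ref{sec:heights} we show that such pull-backs cannot all be small, outside a proper closed set. The results of Section~\ref{sec:generic} imply that orbits rarely visit this closed set, and Section~\ref{sec:orbits} puts the two together.

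Several of the devices are borrowed. Constraining subvarieties with small canonical class through their tangent lifts goes back to Bogomolov~\cite{bog}. Deducing a height inequality from Siu's criterion and a degree count is the method of Habegger~\cite{hab}. The Noetherian induction in Lemma~\ref{lem:return} is a version, in families, of the density argument of Bell, Ghioca, and Tucker~\cite{bgt}.

\section{The generic map: lifting to the Grassmannian}\label{sec:generic}

From now on $k$ has characteristic $p\geq 0$ and infinite transcendence degree over its prime field. It suffices to find an open set as in Theorem~\ref{th:main} over this one field. Indeed, the union of its conjugates under $\operatorname{Aut}(k)$ is defined over the prime field, and any pair $(f,V)$ in characteristic $p$ is defined over a field that embeds in $k$.

Write $S=\Hom_d^N$ and $\Phi(f,x)=(f,f(x))$, so that $\Phi$ is a finite flat endomorphism of $S\times\PP^N$ of degree $d^N$. Identify $\AA^N$ with the chart $X_0\neq 0$. We call $x$ \emph{regular} for $f$ if $x$ and $f(x)$ lie in $\AA^N$ and the Jacobian matrix $Df(x)$ is invertible. For $0<r<N$, let $\Gr(r,N)$ be the Grassmannian of $r$-dimensional subspaces of $k^N$, and set
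\[\GG_r=\PP^N\times\Gr(r,N),\qquad f_*(x,P)=(f(x),Df(x)P)\quad\text{for regular }x.\]
This defines a rational self-map $\Phi_r$ of $S\times\GG_r$. A subvariety dominating $S\times\PP^N$ is \emph{periodic} if some iterate of $\Phi_r$ maps it into itself. We use the same language for a single separable $f$.

\subsection{Periodic subvarieties}
In characteristic $0$ the next lemma is Fakhruddin's theorem. His proof rests on the Galois theory of the periodic points of $z^d+c$, which we must avoid, but we follow him in studying several families through the power map.

\begin{lemma}\label{lem:base}
Let $\cV\subseteq S\times\PP^N$ be a closed subvariety dominating $S$, of relative dimension $r>0$. If $\Phi^m(\cV)=\cV$ for some $m\geq 1$, then $r=N$.
\end{lemma}

\begin{proof}
We first check that every fibre $\cV_f$ has dimension at most $r$. Since $f^m$ maps $\cV_f$ onto itself, we may enlarge $m$ so that it fixes a given component $Z$. By~\eqref{eq:proj}, $\Phi^m$ has degree $d^{mr}$ on $\cV$ and degree $d^{m\dim Z}$ on $Z$. Let $\mathfrak{m}$ be the maximal ideal of $\cO_{\cV,Z}$, and $\mathfrak{n}\subseteq\mathfrak{m}$ the ideal generated by its pull-back. The projection formula for Samuel multiplicities~\cite[Example~4.3.6]{fulton} gives
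\[d^{mr}e(\mathfrak{m})\geq d^{m\dim Z}e(\mathfrak{n})\geq d^{m\dim Z}e(\mathfrak{m}),\]
so $\dim Z\leq r$.

Now let $S'\subseteq S$ be the smooth family of maps
\[[X_0^d:\cdots:X_{N-1}^d:t^{-1}Q(X_0,\dots,X_N)],\]
where $t\neq 0$ and $Q$ is any form of degree $d$ monic in $X_N$. Each component of $\cV\cap(S'\times\PP^N)$ is periodic and has dimension at least $\dim S'+r$. By the first paragraph it dominates $S'$, and its generic fibre $W$, a variety over $K=k(S')$, has dimension $r$. We claim that $W$ is a cone with vertex $o=[0:\cdots:0:1]$.

Suppose not. The periodic points of a polarized endomorphism of a projective variety, over any algebraically closed field, are Zariski dense~\cite[Theorem~5.1]{fak03}. So there are infinitely many periodic $x\in W(\overline K)\setminus\{o\}$ for which the line through $o$ and $x$ meets $W$ in at most $\deg W$ points. The projection $y\in\PP^{N-1}$ of such a point is periodic for the power map, hence defined over $k$, and so $x$ has at most $\deg W$ conjugates over $K$. The exact period $n$ of $y$ is unbounded as $x$ varies. We will contradict this by showing that $x$ has at least $d^n$ conjugates.

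We may assume that $X_0(y)\neq0$. Write the orbit of $x$ as $(y_j,z_j)\in\AA^{N-1}\times\AA^1$, so that $tz_{j+1}=Q(1,y_j,z_j)$. Let $\ell$ be an affine-linear function on $\AA^{N-1}$ with indeterminate coefficients, and let $K'$ be the field they generate over $k$. There is a valuation of $K$ over $k$, with residue field $K'$, under which $t$ reduces to $0$ and $Q(1,y,z)$ to $z^d+\ell(y)(z+1)$, because this is the generic point of a linear subspace of the space of pairs $(t,Q)$. Extend the valuation to $K(x)$. If $|z_j|>1$ then $|z_{j+1}|>|z_j|$, and so periodicity forces every $z_j$ to be integral. The residue field of $K(x)$ thus contains a root of each polynomial
\[z^d+\ell(y_j)(z+1),\qquad 0\leq j<n.\]
The $\ell(y_j)$ are pairwise non-proportional linear forms in the coefficients of $\ell$. Also, $z^d+u(z+1)$ is separable whenever $u$ is transcendental over $k$. So the $j$th polynomial is Eisenstein at the prime $\ell(y_j)$, and the others are unramified there. The roots therefore generate a separable extension of $K'$ of degree $d^n$, and $K(x)/K$ has separable degree at least $d^n$. This proves the claim.

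It follows that the fibre of $\cV$ over the power map is invariant under the substitutions $X_N\mapsto X_N+cX_i$, for $i<N$. Any other coordinate could have played the role of $X_N$, so this non-empty fibre is invariant under all elementary matrices. It is then $\PP^N$, and $r=N$.
\end{proof}

\subsection{Periodic families of tangent planes}

\begin{lemma}\label{lem:two}
Over some algebraically closed extension $k_1$ of $k$, there are a generic point $g$ of $S$ and distinct regular points $a_1,a_2\in g^{-1}(0)$ with the following property. If $A_i=Dg(a_i)^{-1}$, then $A_1^m$ and $A_2^m$ generate a Zariski dense subgroup of $\GL_N$ for every $m\geq 1$.
\end{lemma}

\begin{proof}
Consider the triples $(g,a_1,a_2)$ in which $a_1\neq a_2$ lie in $\AA^N$, and $g=[G_0:\cdots:G_N]$ is a tuple of forms of degree $d$ with $G_j(a_i)=0$ for $j\geq 1$. They form a projective bundle over the space of pairs $(a_1,a_2)$. This is irreducible of dimension $\dim S$, and it dominates $S$. We take its generic point.

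Let $B$ be an invertible diagonal matrix with distinct eigenvalues. Choose a vector $v$ and a linear form $\lambda$, both with no zero coordinate, such that $\lambda(v)=0$, and choose a linear form $\mu$ with $\mu(v)=1$. The quadratic map
\[x\mapsto B\big(x-2\mu(x)x+\mu(x)(\mu(x)-\lambda(x))v\big)\]
vanishes at $0$ and at $v$, with derivatives $B$ and $-B(1+v\otimes\lambda)$. These are invertible and have no common invariant subspace other than $0$ and $k^N$. Both conditions are open, so they hold for $A_1$ and $A_2$.

Since we may postcompose $g$ with any linear map, each $A_i$ is a generic matrix over $k$, and so $A_i^m$ generates a dense subgroup of the maximal torus containing $A_i$. The two tori generate a closed, connected group which acts irreducibly. Such a group is generated by a maximal torus and the root subgroups it contains~\cite[Proposition~13.20]{borel}. By irreducibility, the directed graph on $\{1,\dots,N\}$ formed by these roots is strongly connected, and taking commutators produces every root subgroup.
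\end{proof}

\begin{lemma}\label{lem:grass}
No proper closed subvariety of $S\times\GG_r$ dominating $S\times\PP^N$ is periodic.
\end{lemma}

\begin{proof}
Let $\cY$ dominate $S\times\PP^N$ and be mapped into itself by $\Phi_r^m$. Over a dense open $O\subseteq S\times\AA^N$ it is flat, and defines a morphism $\theta$ from $O$ to the Hilbert scheme of $\Gr(r,N)$. An inclusion of subschemes with the same Hilbert polynomial is an equality, so
\begin{equation}\label{eq:theta}
\theta(f,f^n(x))=Df^n(x)\,\theta(f,x)
\end{equation}
whenever $m\mid n$, both points lie in $O$, and $x$ is regular for $f^n$.

Take $g$, $a_i$, and $A_i$ from Lemma~\ref{lem:two}, let $R=k_1[[t]]$, and put $f=t^{-1}g$ in affine coordinates. This is again a generic point of $S$. Let $\psi_i$ be the formal inverse of $g$ with $\psi_i(0)=a_i$, and set $\phi_i(x)=\psi_i(tx)$. Then $\phi_i$ is a contraction of $R^N$, with
\[f\circ\phi_i=\mathrm{id},\qquad\phi_i(x)=a_i+O(t),\qquad Df(\phi_i(x))^{-1}=t(A_i+O(t)).\]
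For a word $u$ in $\{1,2\}$, write $\phi_u$ and $A_u$ for the corresponding composition and product. The set $\Lambda=\bigcap_n\bigcup_{|u|=n}\phi_u(R^N)$ is infinite, and $f(\Lambda)=\Lambda$. By Lemma~\ref{lem:base}, the image of $\{f\}\times\Lambda$ in $S\times\PP^N$ is Zariski dense, and so $(f,x)\in O$ for some $x\in\Lambda$.

The Hilbert scheme is projective, so its $k_1((t))$-points may be reduced modulo $t$. By continuity at $x$, there is a word $u$ of length divisible by $m$ such that $\theta(f,\cdot)$ is defined on $\phi_u(R^N)$ and has constant reduction there. Let $\overline\theta$ be the reduction of $\theta(f,x)$. Scalars act trivially on the Grassmannian, so applying~\eqref{eq:theta} at $\phi_u(x)$ and at $\phi_u\phi_i^m(x)$ yields
\[A_u\overline\theta=A_uA_i^m\overline\theta\qquad(i=1,2).\]
Thus $\overline\theta$ is fixed by $\GL_N$. It is the whole Grassmannian, and so $\cY=S\times\GG_r$.
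\end{proof}

\subsection{Monodromy of the preimage tree}
We regard the points of $f^{-i}(w)$ as the vertices at level $i$ of a tree with root $w$. Much as in Odoni's work on generic polynomials~\cite{odoni}, the monodromy is found by producing a transposition at each level.

\begin{lemma}\label{lem:double}
For each $n\geq 1$ there is a geometric point $(f,w)$ of $S\times\PP^N$ with $\#f^{-n}(w)=d^{Nn}-1$.
\end{lemma}

\begin{proof}
Let $q$ be a polynomial of degree $d$ with distinct roots, and set
\[g(x)=\Big(q(x_1),\dots,q(x_{N-1}),\prod_{i=1}^d\big(x_N-\ell_i(x_1,\dots,x_{N-1})\big)\Big).\]
Choose the affine-linear $\ell_i$ to take distinct values at each point of the grid $q(x_1)=\cdots=q(x_{N-1})=0$, except that $\ell_1=\ell_2$ at one such point. Then $g\in S(k)$ and $\#g^{-1}(0)=d^N-1$. After translating the source, $0$ is a simple point of $g^{-1}(0)$. Let $A=Dg(0)^{-1}$, let $\delta=0$ define the branch locus of $g$ in $\AA^N$, and let $\delta_0$ be the homogeneous part of $\delta$ of lowest degree $e\geq1$. After postcomposing $g$ with a general linear map, we may assume that
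\begin{enumerate}
\item[(i)] $\delta_0(A^ja)\neq0$ for $0\leq j<n$ and all nonzero $a\in g^{-1}(0)$;
\item[(ii)] some $b\in k^N$ has $\delta_0(A^{n-1}b)=0$, but $\delta_0(A^jb)\neq 0$ for $0\leq j<n-1$.
\end{enumerate}
Indeed, postcomposition makes $A$ general while fixing $g^{-1}(0)$ and the form $\delta_0\circ A^{-1}$. Power maps on $\GL_N$ are dominant, and we may take $b=A^{-n}b'$ for a fixed nontrivial zero $b'$ of that form.

Let $R$ be the valuation ring of an algebraic closure of $k((t))$, and let $f=t^{-1}g$. The preimages of any $x\in R^N$ lie in $R^N$ and reduce onto $g^{-1}(0)$. There are $d^N-1$ of them if $\delta(tx)=0$, and $d^N$ otherwise. Exactly one reduces to $0$, namely $\phi(x)=\psi(tx)$, where $\psi$ is the formal inverse of $g$ at $0$. In $k[x][[t]]$ we have
\[\delta(t\phi^j(x))=t^{(j+1)e}\big(\delta_0(A^jx)+O(t)\big).\]
By Weierstrass preparation on a general line through $b$, there is a $w\in R^N$ reducing to $b$ with $\delta(t\phi^{n-1}(w))=0$. Every vertex of level less than $n$ above $w$ has the form $\phi^j(x)$ with $j<n$, where either $x=w$ or $x$ reduces to a nonzero point of $g^{-1}(0)$. By (i) and (ii), the only one of these with fewer than $d^N$ preimages is $\phi^{n-1}(w)$.
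\end{proof}

\begin{lemma}\label{lem:mono}
The map $\Phi$ is separable, and has the following properties.
\begin{enumerate}
\item The locus in $S\times\PP^N$ on which $\#f^{-1}(w)<d^N-1$ has codimension at least $2$.
\item The monodromy group of $\Phi^n$ is the full automorphism group of the $d^N$-ary rooted tree of height $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibres in Lemma~\ref{lem:double} contain reduced points, so $\Phi$ is separable. Its critical locus is irreducible: it is fibred homogeneously over the pairs $(x,f(x))$, and the fibre over $(0,0)$ is open in the preimage of $\det=0$ under the surjective linear map $f\mapsto Df(0)$. The locus in (1) is closed, and by Lemma~\ref{lem:double} it is properly contained in the irreducible branch locus.

Over the strict henselization of $S\times\PP^N$ at the point in Lemma~\ref{lem:double}, the cover $\Phi^n$ splits into trivial sheets and one double cover, which is regular and hence integral. So the monodromy group $G_n$ contains a transposition of two leaves, necessarily siblings. The group $G_1$ is doubly transitive, since the triples $(f,x,y)$ with $x\neq y$ and $f(x)=f(y)$ form an irreducible variety, as in Lemma~\ref{lem:two}. Hence $G_1$ is the symmetric group. In general $G_n$ is transitive on level $n-1$. The stabilizer of a vertex $x$ at that level acts on its children as $G_1$, because $(f,x)$ is a generic point of $S\times\PP^N$. Thus $G_n$ contains all transpositions of sibling leaves, and (2) follows by induction.
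\end{proof}

\section{Heights of tangent planes}\label{sec:heights}

Let $V\subseteq\PP^N$ be a subvariety of positive dimension, and let $L=\overline{k(V)}$. An $L$-point $\xi$ of a projective $k$-scheme is a rational map from some finite normal cover $\pi:W\to V$. For a line bundle $A$ on the target, set
\[h_A(\xi)=\frac{\xi^*A\cdot(\pi^*\cO(1))^{\dim V-1}}{\deg\pi}.\]
This is additive in $A$, and it is non-negative if $A$ has a section not vanishing at $\xi$. We write $h$ for the height given by $\cO(1)$ on a projective space or Grassmannian. For $f\in S(k)$ we have $h(f(x))=dh(x)$ exactly. Note also that the heights attached to $V$ and to $f^n(V)$ differ only by a constant factor.

We say that two points $x,y\in f^{-n}(w)$ \emph{separate at level $a$} if $a$ is least with $f^{n-a}(x)\neq f^{n-a}(y)$.

\begin{proposition}\label{prop:height}
Let $M\geq 1$ be an integer.
\begin{enumerate}
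\item Given $0<r<N$ and $a\geq 2$, there exist $n>a$ and a proper closed $\Sigma\subseteq S\times\GG_r$ with the following property. Let $f\in S(k)$ and $(w,P)\in\GG_r(L)$, with $(f,w,P)\notin\Sigma$. Then all points of $f^{-n}(w)$ are regular for $f^n$. If $x_1,x_2,x_3$ are such points, with $x_1,x_2$ separating at level $1$ and $x_2,x_3$ at level $a$, then the planes $P_i=Df^n(x_i)^{-1}P$ satisfy
\[h(P_1)+h(P_2)+h(P_3)\geq Mh(x_1).\]
\item There exist $n>1$ and a proper closed $\Sigma\subseteq S\times\GG_1$ with the following property. Let $f\in S(k)$ and $(w,[v])\in\GG_1(L)$, with $(f,w,[v])\notin\Sigma$. Then all points of $f^{-n}(w)$ are regular for $f^n$. If two of them, $x_1$ and $x_2$, separate at level $1$, then the vectors $v_i=Df^n(x_i)^{-1}v$ define a point of $\PP^{2N-1}(L)$ with
\[h([v_1:v_2])\geq Mh(x_1).\]
\end{enumerate}
In both cases $n$ and $\Sigma$ are independent of $V$.
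\end{proposition}

We prove the two parts together. In case (1), put $s=3$ and $T_0=\Gr(r,N)^3$. In case (2), put $s=2$, $r=a=1$, and $T_0=\PP^{2N-1}$. Let $T=(\PP^N)^s\times T_0$, with its Segre--Pl\"ucker polarization $A$. Implied constants below do not depend on $n$.

Let $\cY$ be the variety of tuples $(f,w,P,x_1,\dots,x_s)$ in which the $x_i\in f^{-n}(w)$ are regular for $f^n$ and separate as prescribed. It is \'etale over $S\times\GG_r$, and it is irreducible by Lemma~\ref{lem:mono}. Recording the $x_i$ together with $(P_1,P_2,P_3)$, or with $[v_1:v_2]$, embeds $\cY$ as a locally closed subvariety of $S\times T$. Let $\overline\cY$ be its closure in $S\times\GG_r\times T$, and let $Y$ be the generic fibre of $\overline\cY\to S$, of dimension $\nu=\dim\GG_r$. On $Y$ we have the nef classes $A$ and $H=x_1^*\cO(1)$.

\begin{lemma}\label{lem:upper}
We have $A^{\nu-1}\cdot H\ll d^{(sN-1)n}$.
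\end{lemma}

\begin{proof}
Let $\Theta$ be the pull-back to $Y$ of $\cO(1,1)$ on $\GG_r$. The entries of $Df^n(x)^{-1}$ are quotients of polynomials of degree at most $2Nd^n$. So $Y\to T$ is given by forms of degree $O(d^n)$ in the $x_i$ and of degree $O(1)$ in $P$. As $x_i^*\cO(d^n)=w^*\cO(1)$, it follows that $C\Theta-A$ is effective for some $C$ independent of $n$. Hence
\[A^{\nu-1}\cdot H\leq C^{\nu-1}\Theta^{\nu-1}\cdot H\leq C^{\nu-1}d^{-n}\Theta^\nu.\]
Finally $\Theta^\nu\ll d^{sNn}$, since $Y\to\GG_r$ has degree at most $d^{sNn}$.
\end{proof}

\begin{lemma}\label{lem:lower}
For $n>a$ we have $A^\nu\gg d^{sNn}$.
\end{lemma}

\begin{proof}
By the degree of a locally closed set we mean the sum of the degrees of the components of its closure. For any $f_0\in S(k)$, the fibre $\cY_{f_0}\subseteq T$ satisfies
\begin{equation}\label{eq:semi}\deg\cY_{f_0}\leq A^\nu.\end{equation}
Indeed, a general linear space of codimension $\nu$ meets $\cY_{f_0}$ transversally in $\deg\cY_{f_0}$ points. Since $\cY$ is smooth over $S$, its intersection with this linear space is \'etale over $S$ near those points. The generic fibre therefore meets the linear space in at least as many isolated points.

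We will apply this to a symmetric power. Let $\tau\in k$ be transcendental over the prime field, and set
\[g(z)=\begin{cases}z^d+\tau&\text{if }p\nmid d,\\ z^d+z^{d-1}+\tau&\text{if }p\mid d\text{ and }d>2,\\ \tau(z+1+1/z)&\text{if }p=d=2.\end{cases}\]
Then $g$ is separable, fixes $\infty$, and has exactly one critical point $c\in\AA^1$, namely $0$, $0$, or $1$. The orbit of $c$ is infinite, since $g^j(c)$ has a pole of increasing order at $\tau=\infty$. Let $f_0\in S(k)$ be the map induced by $g$ on $\operatorname{Sym}^N\PP^1=\PP^N$. Thus $f_0\circ\pi=\pi\circ(g\times\cdots\times g)$, where $\pi:\AA^N\to\AA^N$ is given by the elementary symmetric functions.

Let $\Gamma\subseteq\AA^s$ be the curve of tuples $(z_1,\dots,z_s)$ which have a common finite image under $g^n$ and separate as prescribed. It may be reducible, but each component dominates $\AA^1$. Put $u_i=(g^n)'(z_i)$, and let $\Gamma_i\subseteq\Gamma$ be the finite set on which $u_i$ vanishes and the other $u_{i'}$ do not. The point $c$ occurs exactly once in the preimage tree of $g^{a+1}(c)$, at level $a+1$. Choose $s$ vertices at that level which separate as prescribed, the $i$th being $c$. Each has $d^{n-a-1}$ distinct descendants at level $n$, and so
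\[\#\Gamma_i\geq d^{s(n-a-1)}.\]

On $\Gamma^N$, write $m_{i,j}$ for the function $u_i/u_1$ on the $j$th factor. Define $\varphi:\Gamma^N\dashrightarrow\AA^N$, in cases (1) and (2) respectively, by
\[\varphi=\Big(\frac{m_{2,1}}{m_{2,N}},\dots,\frac{m_{2,N-1}}{m_{2,N}},\frac{m_{3,N}}{m_{3,1}}\Big)\qquad\text{and}\qquad\varphi=(m_{2,1},\dots,m_{2,N}).\]
At each point of $\Gamma_2^{N-1}\times\Gamma_3$, respectively $\Gamma_2^N$, this map is defined and has an isolated zero. By B\'ezout's inequality, the graph $\Gamma'\subseteq\AA^{sN}\times\AA^N$ of $\varphi$ satisfies
\begin{equation}\label{eq:graph}\deg\Gamma'\geq d^{sN(n-a-1)}.\end{equation}

It remains to compare $\Gamma'$ with $\cY_{f_0}$. Regard a general point of a component of $\Gamma^N$ as a tuple $\mathbf{z}_1,\dots,\mathbf{z}_s\in\AA^N$. Their common image $\mathbf{w}$ has distinct coordinates. So the points $x_i=\pi(\mathbf{z}_i)$ are regular for $f_0^n$ and separate as prescribed, and
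\[Df_0^n(x_i)D\pi(\mathbf{z}_i)=D\pi(\mathbf{w})\Delta_i,\]
where $\Delta_i$ is diagonal and $\Delta_i\Delta_1^{-1}=\operatorname{diag}(m_{i,1},\dots,m_{i,N})$. In case (1), this last matrix carries $D\pi(\mathbf{z}_i)^{-1}P_i$ to $D\pi(\mathbf{z}_1)^{-1}P_1$. For general $P$, each $m_{i,j}/m_{i,j'}$ is then a ratio of products of Pl\"ucker coordinates of these two planes: compare two index sets which differ by exchanging $j$ and $j'$, as we may because $0<r<N$. In case (2), $m_{2,j}$ is the ratio of the $j$th coordinates of $D\pi(\mathbf{z}_1)^{-1}v_1$ and $D\pi(\mathbf{z}_2)^{-1}v_2$.

These formulas define a rational map $\chi:\AA^{sN}\times T_0\dashrightarrow\AA^{sN}\times\AA^N$ which does not depend on $n$. Neither does the quasi-finite map $\rho=\pi^s\times\mathrm{id}:\AA^{sN}\times T_0\to T$. Each component of $\Gamma^N$, together with a varying $P$, sweeps out a $\nu$-dimensional subset of $\rho^{-1}(\cY_{f_0})$, which must be dense in a component. So each component of $\Gamma'$ is dominated, through $\chi$, by a component of $\rho^{-1}(\cY_{f_0})$. By B\'ezout's inequality again, taking preimages and images under fixed maps multiplies degrees by at most a constant. Thus $\deg\Gamma'\ll\deg\cY_{f_0}$, and we conclude with~\eqref{eq:semi} and~\eqref{eq:graph}.
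\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Siu's criterion states that a difference $A-B$ of nef classes on a projective variety of dimension $\nu$ is big if $A^\nu>\nu A^{\nu-1}\cdot B$; the proof in~\cite[Theorem~2.2.15]{laz} is valid over any infinite field. By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, we may fix $n$ so large that $A-(M+3)H$ is big on $Y$. Some positive multiple of it has a nonzero section, which extends to $\overline\cY$ over a dense open $S^\circ\subseteq S$.

Since $\overline\cY$ is irreducible and generically finite over $S\times\GG_r$, the image of the zero locus is not dense. Let $\Sigma$ be the union of its closure, the locus $f\notin S^\circ$, and the locus on which some point of $f^{-n}(w)$ is not regular for $f^n$. Off $\Sigma$, the data in the proposition form an $L$-point of the projective $k$-scheme $\overline\cY_f$ at which the section does not vanish. So $h_A\geq(M+3)h(x_1)$ there. The $h(x_i)$ are all equal, and subtracting them gives the result.
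\end{proof}

\section{Degrees along an orbit}\label{sec:orbits}

\subsection{Returns to a closed set}
Write $\dens$ for upper density. For any set $J$ of natural numbers and any $l_0\geq 1$,
\begin{equation}\label{eq:gaps}
\dens(J)\leq\frac1{l_0}+\sum_{l=1}^{l_0}\dens\{j:j\in J\text{ and }j+l\in J\},
\end{equation}
because the elements of $J$ not counted in the sum are more than $l_0$ apart.

A \emph{trajectory} of $f$ in $\GG_r$ is a sequence of scheme points $\xi_j\in\GG_r$ with two properties. First, $\xi_j$ lies over the generic point $\eta_j$ of $f^j(V)$, for some $V\subseteq\PP^N$ of positive dimension. Second, $\xi_{j+1}=f_*(\xi_j)$ whenever $\eta_j$ is regular.

\begin{lemma}\label{lem:return}
Let $B$ be either $S$ or a single separable map in $S(k)$. Suppose that
\begin{enumerate}
\item[(i)] no subvariety of $B\times\PP^N$ dominating $B$, with relative dimension strictly between $0$ and $N$, is periodic;
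\item[(ii)] no proper subvariety of $B\times\GG_r$ dominating $B\times\PP^N$ is periodic.
\end{enumerate}
Then for each proper closed $\Sigma\subseteq B\times\GG_r$ and each $\epsilon>0$, there is a dense open $B'\subseteq B$ such that $\dens\{j:(f,\xi_j)\in\Sigma\}\leq\epsilon$ for every $f\in B'(k)$ and every trajectory of $f$.
\end{lemma}

For $B=S$, the hypotheses hold by Lemmas~\ref{lem:base} and~\ref{lem:grass}.

\begin{proof}
Call $\Sigma$ negligible if the conclusion holds for every $\epsilon$. Finite unions and closed subsets of negligible sets are negligible. By~\eqref{eq:gaps}, $\Sigma$ is negligible provided that, for each $l\geq 1$, some negligible set contains $(f,\xi_j)$ whenever both $(f,\xi_j)$ and $(f,\xi_{j+l})$ lie in $\Sigma$.

Suppose that $Z\subsetneq B\times\PP^N$ is a minimal closed set for which $Z\times\Gr(r,N)$ is not negligible. Then $Z$ is irreducible. It dominates $B$ with positive relative dimension, since a finite fibre contains no $\eta_j$. By (i), each $Z\cap\Phi^{-l}(Z)$ is smaller than $Z$, and the criterion above gives a contradiction.

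A minimal non-negligible $\Sigma\subsetneq B\times\GG_r$ is therefore irreducible and dominates $B\times\PP^N$. Let $\Sigma_l$ consist of the points of $\Sigma$ for which either one of the first $l$ steps is not regular, or the image under $\Phi_r^l$ lies in $\Sigma$. This set is closed, and smaller than $\Sigma$ by (ii). The criterion again gives a contradiction.
\end{proof}

\subsection{A first estimate}
For $V\subseteq\PP^N$ of dimension $r>0$, with normalization $\widetilde V$ and hyperplane class $H$, set
\[\kappa(V)=\frac{K_{\widetilde V}\cdot H^{r-1}}{H^r},\qquad\sigma(V)=\kappa(V)+N+1.\]
Suppose that the generic point $x$ of $V$ lies in $\AA^N$. The Pl\"ucker coordinates of $T_xV$ are the $r$-fold wedges of the differentials of the affine coordinates. These are sections of $K_{\widetilde V}+2rH$, and so
\begin{equation}\label{eq:gauss}
h(T_xV)\leq(\kappa(V)+2r)h(x).
\end{equation}
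The next lemma controls $\kappa$ under push-forward. It amounts to the Hurwitz formula when $q=1$, and is proved in Appendix~\ref{ap:can}.

\begin{lemma}\label{lem:sigma}
If $f|_V$ has inseparable degree $q$, then
\[\sigma(f(V))\leq\tfrac34\,q\max\{\sigma(V),2N+2\}.\]
\end{lemma}

Given $f$ and $V$ with $0<r=\dim V<N$, write $V_j=f^j(V)$, with generic point $\eta_j$, and set
\begin{gather*}
J_0=\{j:\eta_j\text{ is not regular}\},\qquad J_1=\{j:\kappa(V_j)>N+1\},\\
J=\{j\notin J_0:\deg(f|_{V_j})>1\}.
\end{gather*}
Each $f|_{V_j}$ has degree at most $d^N$, and its inseparable degree $q_j$ is $1$ for $j\notin J_0$. Put $b_j=\log\max\{1,\sigma(V_j)/(2N+2)\}$. By Lemma~\ref{lem:sigma} we have $b_{j+1}\leq b_j+\log q_j$, and we may subtract $\log(4/3)$ from the right-hand side when $j+1\in J_1$. Summing over $j$ gives
\begin{equation}\label{eq:J1}
\dens(J_1)\leq\frac{N\log d}{\log(4/3)}\,\dens(J_0).
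\end{equation}
From here on, Proposition~\ref{prop:height} is applied with $M=13N$.

\begin{proposition}\label{prop:half}
For $f$ in a dense open subset of $S$, every $V$ with $0<\dim V<N$ satisfies $\deg(f^m|_V)\leq d^{m/2+o(m)}$. In particular, no such $V$ is periodic.
\end{proposition}

\begin{proof}
We may fix $r=\dim V$. Call a set of indices, depending on $f$ and $V$, \emph{thin} if its upper density can be made arbitrarily small, uniformly in $V$, by restricting $f$ to a dense open set. The points $\xi_j=(\eta_j,T_{\eta_j}V_j)$ form a trajectory in $\GG_r$, where we choose any plane if $\eta_j\notin\AA^N$. By Lemma~\ref{lem:return} and~\eqref{eq:J1}, the sets $J_0$ and $J_1$ are thin.

Fix $a\geq 2$, and take $n$ and $\Sigma$ from Proposition~\ref{prop:height}(1). Suppose that $m\geq n$, and that $m-1$ and $m-a$ both lie in $J$. Let $L=\overline{k(V_m)}$, and let $w\in V_m(L)$ be the generic point. Then $w$ has at least two preimages in $V_{m-1}$, and each generic point of $V_{m-a+1}$ has at least two in $V_{m-a}$. So there are $x_1,x_2,x_3\in V_{m-n}(L)$ above $w$ which separate as in Proposition~\ref{prop:height}(1). If $(f,\xi_m)\notin\Sigma$, then $P_i=T_{x_i}V_{m-n}$, and~\eqref{eq:gauss} gives
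\[13N\leq 3(\kappa(V_{m-n})+2r).\]
This forces $m-n\in J_1$. By Lemma~\ref{lem:return}, the set of such $m$ is therefore thin.

Since $a$ was arbitrary, \eqref{eq:gaps} shows that $J$ is thin. We may thus arrange that $\dens(J\cup J_0)\leq 1/(2N)$, which gives the bound. A periodic $V$ would have $\deg(f^m|_V)\gg d^{mr}$, by~\eqref{eq:proj}.
\end{proof}

\subsection{Passing to a single open set}
In the argument just given, the open set shrinks as the density tends to $0$. To avoid this, we verify hypothesis (ii) of Lemma~\ref{lem:return} for individual maps.

\begin{proposition}\label{prop:webs}
For $f$ in a dense open subset of $S$, no proper subvariety of $\GG_1$ dominating $\PP^N$ is periodic under $f_*$.
\end{proposition}

\begin{proof}
We first exclude periodic \emph{multisections} of $\GG_r\to\PP^N$, for each $0<r<N$. By this we mean periodic trajectories $(\xi_j)$ consisting of closed points of the generic fibre. Let $\beta_j=h(P)/h(x)$, where $(x,P)$ is a geometric point at $\xi_j$. Up to a scalar, the entries of $Df$ are polynomials of degree at most $2d$, so $d\beta_{j+1}\leq\beta_j+2rd$. By periodicity, $\beta_j\leq 4r$ for all $j$.

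For generic $x$, the matrix $Df(x)$ injects the finite set of planes of $\xi_j$ at $x$ into the set of planes of $\xi_{j+1}$ at $f(x)$. By periodicity again, these injections are bijections. So if $(w,P)$ lies at $\xi_j$, then all of its pull-backs $(x_i,P_i)$ under $f^n$ lie at $\xi_{j-n}$, and any three of them have $\sum h(P_i)\leq 12Nh(x_1)$. Proposition~\ref{prop:height}(1), with $a=2$, now gives $(f,\xi_j)\in\Sigma$ for every $j$. Lemma~\ref{lem:return} with $\epsilon=1/2$ rules this out on a dense open subset of $S$.

We may also assume that $f$ is separable, that it satisfies Proposition~\ref{prop:half}, and (by Lemma~\ref{lem:mono}) that $\#f^{-1}(w)\geq d^N-1$ outside codimension $2$. Then the differential of $f$ has corank $1$ at a general point of each critical component, and every irreducible hypersurface is the image of a non-critical one. Since no hypersurface is periodic, some critical component $C_0$ has no critical forward image. We thus obtain distinct irreducible hypersurfaces $C_j$, for $j\in\ZZ$, with $f(C_j)=C_{j+1}$, of which only $C_0$ is critical.

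Now let $Z\subsetneq\GG_1$ dominate $\PP^N$ and be mapped into itself by $f_*^m$. The components of its geometric generic fibre are conjugate proper subvarieties of $\PP^{N-1}$. If they were contained in hyperplanes, their linear spans would form a periodic multisection. If they were cones, their vertices would. Hence there is a dense open $O\subseteq\AA^N$ over which the components of the fibres $Z_x$ all have the same dimension, and none is a cone or lies in a hyperplane.

Take a large multiple $j$ of $m$ and a general $x\in C_{-j}$. Then $x$ and $y=f^{2j}(x)$ lie in $O$, and $Df^{2j}(x)$ has rank $N-1$. Away from its kernel, this matrix maps $Z_x$ into $Z_y$. A component of $Z_x$ is not a cone, so its image has the same dimension, and is dense in a component of $Z_y$. That component lies in a hyperplane, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $n$ and $\Sigma$ from Proposition~\ref{prop:height}(2). Let $U$ be a dense open set of separable maps on which Propositions~\ref{prop:half} and~\ref{prop:webs} hold, and on which $\Sigma_f\neq\GG_1$. Fix $f\in U(k)$ and $V$, where we may assume that $0<r=\dim V<N$.

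Let $\xi_j\in\GG_1$ be the generic point of $\PP(T_{\eta_j}V_j)$, or any point over $\eta_j$ if $\eta_j\notin\AA^N$. This is a trajectory, and Lemma~\ref{lem:return} applies with $B=\{f\}$. Together with~\eqref{eq:J1}, it shows that $J_0$, $J_1$, and $\{j:\xi_j\in\Sigma_f\}$ have density zero. We must show that $J$ does too.

We first bound $\kappa(V_m)$ from below, using the following theorem of Miyaoka and Mori, valid in any characteristic~\cite[Theorem~II.5.8]{kollar}. Let $C$ be a curve in the smooth locus of an $r$-dimensional projective variety, with $K\cdot C<0$, and let $H$ be nef. Then through each point of $C$ passes a rational curve of $H$-degree at most $2r(H\cdot C)/(-K\cdot C)$.

If $\kappa(V_m)<0$, apply this to a general complete intersection curve in $\widetilde V_m$. We obtain a curve in $V_m$, of degree at most $2r/|\kappa(V_m)|$, meeting the locus over which $V\to V_m$ is flat. A curve in $V$ above it covers it with degree at most $\deg(f^m|_V)$. By~\eqref{eq:proj} and Proposition~\ref{prop:half},
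\[|\kappa(V_m)|\leq 2rd^{-m}\deg(f^m|_V)\leq d^{-m/2+o(m)}.\]
So $\kappa(V_m)\geq-d^{-n}$ for all large $m$.

It now suffices to derive a contradiction from the assumption that $m$ is large, $m-1\in J$, $m-n\notin J_1$, and $\xi_m\notin\Sigma_f$. Let $w$ be the generic point of $V_m$, and choose geometric points $x_1,x_2$ of $V_{m-n}$ above $w$ which separate at level $1$. They are regular for $f^n$, so $k(x_1,x_2)$ is separable over $k(w)$. Let $W$ be the normalization of $V_m$ in this field, and let $H=x_1^*\cO(1)$, which is numerically equivalent to $x_2^*\cO(1)$ and to $d^{-n}w^*\cO(1)$.

Away from codimension $2$, the fibre square of $\widetilde V_{m-n}$ over $\widetilde V_m$ is a reduced local complete intersection, and $W$ normalizes one of its components. By adjunction,
\[K_W\leq x_1^*K_{\widetilde V_{m-n}}+x_2^*K_{\widetilde V_{m-n}}-w^*K_{\widetilde V_m},\]
the difference being the conductor. Therefore
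\[\frac{K_W\cdot H^{r-1}}{H^r}\leq 2\kappa(V_{m-n})-d^n\kappa(V_m)\leq 2N+3.\]

Let $y_2,\dots,y_r$ be general $k$-linear combinations of the affine coordinates of $x_1$, and let $\partial$ be a nonzero $k$-derivation of $k(W)$ which kills them. Put $v=\partial w$ and $v_i=\partial x_i$, so that $v_i=Df^n(x_i)^{-1}v$. As the $y_i$ vary, the points $[v]$ are Zariski dense in $\PP(T_wV_m)$, and so we may assume that $(w,[v])\notin\Sigma_f$. The coordinates of $[v_1:v_2]$ are proportional to the forms $dz\wedge dy_2\wedge\cdots\wedge dy_r$, where $z$ runs over the affine coordinates of $x_1$ and $x_2$. These are all sections of $K_W+x_1^*\cO(2r)+x_2^*\cO(2)$, and hence
\[h([v_1:v_2])\leq(2N+2r+5)h(x_1)<13Nh(x_1).\]
This contradicts Proposition~\ref{prop:height}(2).

So $f|_{V_j}$ is birational outside the set $J\cup J_0$, which has density zero. As each $f|_{V_j}$ has degree at most $d^N$, we get $\deg(f^m|_V)=e^{o(m)}$, and~\eqref{eq:proj} gives the limit.
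\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Take $U$ as above, defined over $\FF_p$. A preperiodic subvariety has images of bounded degree, so no $f\in U$ has one of intermediate dimension. The complement of $U$ lies in a hypersurface, which gives (1).

The Zariski closure of an infinite orbit has a periodic component of positive dimension, and so is all of $\PP^N$. For $i\neq j$, the equation $f^i(x)=f^j(x)$ has finitely many solutions, since $\cO(d^i)$ and $\cO(d^j)$ agree on its solution set. Preperiodic points are therefore algebraic over $\FF_p$, which gives (2).

Finally, the maps in $U$ are separable, and their critical loci are non-empty hypersurfaces. No component of such a locus is preperiodic, which gives (3).
\end{proof}

\appendix

\section{The canonical class of an image}\label{ap:can}

Even when $f$ is separable, its restriction to a subvariety of the critical locus need not be. Here we bound the effect of such a restriction on the canonical class. Inequalities between Weil divisors are up to linear equivalence, and we discard closed sets of codimension $2$ freely.

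We use the following formula~\cite{ekedahl}. Let $\mathcal{F}\subseteq T_W$ be a subbundle of the tangent bundle of a smooth variety in characteristic $p>0$, closed under brackets and $p$th powers. Then the quotient $\pi:W\to W/\mathcal{F}$ is purely inseparable of degree $p^{\operatorname{rank}\mathcal{F}}$, and
\[\pi^*K_{W/\mathcal{F}}=K_W-(p-1)c_1(\mathcal{F}).\]

\begin{proof}[Proof of Lemma~\ref{lem:sigma}]
For a normal variety $W$ with a finite surjection $\psi:W\to f(V)$, put
\[E_W=K_W+(N+1)\psi^*\cO(1).\]
Let $W'$ be the normalization of $f(V)$. If $\psi$ is separable, the Hurwitz formula shows that the pull-back of $E_{W'}$ is at most $E_W$.

Otherwise, let $\mathcal{F}\neq0$ be the kernel of $T_W\to\psi^*T_{\PP^N}$. It consists of the derivations which kill $k(f(V))$. So it is closed under brackets and $p$th powers, and $\psi$ factors through $W/\mathcal{F}$. The sheaf $T_W/\mathcal{F}$ embeds in the globally generated bundle $\psi^*T_{\PP^N}$, whose quotients have effective first Chern class. Hence $c_1(T_W/\mathcal{F})\leq(N+1)\psi^*\cO(1)$, that is, $-c_1(\mathcal{F})\leq E_W$. It follows that
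\[\pi^*E_{W/\mathcal{F}}\leq pE_W.\]

Starting from $W=\widetilde V$, we reach a separable map after at most $\log_pq$ such steps. So the pull-back of $E_{W'}$ to $\widetilde V$ is at most $q'E_{\widetilde V}$, for some $1\leq q'\leq q$. On $\widetilde V$ we have $\psi^*\cO(1)=dH$, and intersecting with $H^{r-1}$ gives
\[d\,\sigma(f(V))\leq q'\big(\sigma(V)+(N+1)(d-1)\big)\leq q\,\frac{d+1}{2}\max\{\sigma(V),2N+2\}.\]
Since $(d+1)/(2d)\leq 3/4$, the lemma follows.
\end{proof}

\end{document}
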